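\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{\textbf{Proposition}}
\newtheorem{lemma}[proposition]{\textbf{Lemma}}
\newtheorem{corollary}[proposition]{\textbf{Corollary}}
\newtheorem{theorem}[proposition]{\textbf{Theorem}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{\textbf{Definition}}
\newtheorem{remark}[proposition]{\textbf{Remark}}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\gf}{\mathfrak g}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

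\begin{document}
\title[The Nahm--Schmid flow and isospectral deformations]{The Nahm--Schmid flow\\ and Isospectral Deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the Nahm--Schmid equations to deform Riemannian metrics without changing their spectra. We show that the Steklov spectrum does not determine the volume in any dimension $n\geq 4$. On a ball of dimension at least six, the volume can vary along an isospectral family of metrics that are Euclidean near the boundary. By factorising a solution of the equations, we also obtain Laplace isospectral deformations on the simply connected six-manifold $S^3\times S^3$, and deformations with varying curvature in dimension five.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Inverse spectral geometry asks which features of a Riemannian manifold can be recovered from the eigenvalues of a natural operator. On a closed manifold the usual choice is the Laplacian. On a manifold with boundary there is also the Dirichlet-to-Neumann operator, whose eigenvalues describe the vibrations of a body with all of its mass on the boundary \cite{GP,CGGS}.

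\begin{definition}
Let $(M^n,g)$ be a compact connected Riemannian manifold with non-empty boundary and outward unit normal $\nu$. Its \emph{Steklov spectrum} is the sequence of numbers $\sigma$, repeated according to multiplicity, for which there is a non-zero harmonic function $u$ with $\partial_\nu u=\sigma u$ on $\partial M$.
\end{definition}

By Weyl's law, the Laplace spectrum determines the volume. The invariants obtained from the asymptotics of the Steklov spectrum, on the other hand, only see the metric near the boundary \cite{PS}. For $n=2$ the area is certainly not determined, because a conformal change in the interior does not affect harmonic functions. For $n\geq3$ this invariance is absent, and a real-analytic metric is even determined by its Dirichlet-to-Neumann operator \cite{LaU}. It is then natural to ask whether the eigenvalues alone determine the volume. The Steklov isospectral manifolds of dimension $n\geq3$ known to us are cylinders over Laplace isospectral manifolds \cite{GP} and the examples of Gordon, Herbrich and Webb \cite{GHW}. In all of them the volumes agree.

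The main source of isospectral manifolds with different local geometry is the torus action method of Gordon and Schueth, adapted to the Steklov problem in \cite{GHW}. Let $\TT^2=\R^2/2\pi\Z^2$ act on $M$ with generating vector fields $Z_1,Z_2$. For $\mu\in\Z^2$, put
$$H_\mu=\{u\in H^1(M,\C)\ |\ Z_ju=\ii\mu_ju,\ j=1,2\},$$
and write $E_g(u)=\int_M|\dd u|_g^2\,\dd v_g$. We shall use the method in the following form.

\begin{proposition}[cf.\ \cite{Go94,Sch01b,GHW}]\label{torus}
Let $g,g'$ be $\TT^2$-invariant metrics on a compact connected manifold $M$, and let a compact Lie group $G$ act on $M$, commuting with $\TT^2$. Assume that for every $\mu\in\Z^2$ there is $k_\mu\in G$ such that
$$E_g(u\circ k_\mu)=E_{g'}(u)\qquad\text{for all }u\in H_\mu.$$
\begin{itemize}
\item[a)] If $M$ is closed, and $g,g'$ induce the same $G$-invariant measure on $M$, then they have the same Laplace spectrum.
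\item[b)] If $\partial M\neq\emptyset$, and $g,g'$ induce the same $G$-invariant measure on $\partial M$, then they have the same Steklov spectrum.
\end{itemize}
\end{proposition}

In the constructions of \cite{Go94,GGSWW,Sch99,Sch01a,Go01,Sch01b,GHW} one varies a connection for the torus action. This leaves the volume form unchanged, and the algebraic input depends \emph{linearly} on $\mu$. Our starting point is that b) imposes no condition on the measure in the interior. One may therefore vary the metric along the torus orbits, and the input then depends \emph{quadratically} on $\mu$.

Such input is supplied by the Nahm--Schmid equations, the split-signature form of Nahm's equations studied by Bielawski, Rom\~ao and R\"oser \cite{BRR}. They show that the flow exists for all time, that it preserves the spectrum of a quadratic matrix polynomial which is hermitian on the unit circle (up to a scalar factor), and that it lifts to the linear factors of this polynomial when the latter is positive. We read the circle as the set of directions of the weights $\mu$, and obtain the following results.
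\begin{itemize}
\item[(i)] In every dimension $n\geq4$ there are Steklov isospectral metrics which agree near the boundary and have an arbitrarily large ratio of volumes (Theorem~\ref{pairs}).
\item[(ii)] On the ball of any dimension $n\geq6$, and on $B^3\times\TT^2$, there are smooth families of Steklov isospectral metrics with varying volume. They are arbitrarily close to the flat metric and equal to it near the boundary (Theorem~\ref{balls}).
\item[(iii)] There are continuous families of Laplace isospectral metrics on $S^3\times S^3$ and on $S^3\times\TT^2$, no two of which are locally isometric (Corollary~\ref{low}).
\end{itemize}

For comparison, \cite{GHW} gives Steklov isospectral pairs on balls of dimension at least six, and deformations in dimension at least eight. For the Laplacian, the deformations of Gordon and Wilson \cite{GW} do not change the local geometry. Deformations of closed manifolds that do change it were found on $S^m\times\TT^2$, $m\geq4$, in \cite{GGSWW}. Simply connected ones were found by Schueth \cite{Sch99}, and later on spheres by Gordon \cite{Go01} and by Schueth \cite{Sch01b}, down to $S^7$. To our knowledge these dimensions, six and seven respectively, have remained the lowest ones; (iii) lowers each by one. Isospectral \emph{pairs} exist in smaller dimensions, on $S^2\times\TT^2$ and on $S^5$ \cite{Sch01a,Sch01b}. We do not settle the volume question for $n=3$, and we obtain no deformations in dimension four or less.

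In Section 2 we collect the properties of the Nahm--Schmid flow that we need. Section 3 turns solutions into Steklov isospectral metrics and computes how the volume evolves. In Section 4 we factorise one particular solution, and use the factor to deform the Laplacian.

\section{The Nahm--Schmid equations and quadratic pencils}

Let $G$ be a compact connected Lie group, and fix an invariant inner product on its Lie algebra $\gf$. Throughout, we write $z=\mu_1+\ii\mu_2$ for $\mu\in\R^2$.

\begin{definition}
Let $W$ be an orthogonal representation of $G$. A \emph{quadratic pencil} in $W$ is a map $Q(\mu)=\sum_{j,k}Q^{jk}\mu_j\mu_k$ on $\R^2$, with $Q^{jk}=Q^{kj}\in W$. Two pencils $Q,Q'$ are \emph{isospectral} if $Q(\mu)$ and $Q'(\mu)$ lie in the same $G$-orbit for every $\mu$.
\end{definition}

For a symmetric $2\times2$ matrix $P$ we put $Q[P]=\sum Q^{jk}P_{jk}$, so that $Q[\mu\mu^{\rm T}]=Q(\mu)$.

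The (reduced) Nahm--Schmid equations for $\gf$-valued functions $T_1,T_2,T_3$ of $t$ are
\begin{equation}\label{NS}
\dot T_1=-[T_2,T_3],\qquad \dot T_2=[T_3,T_1],\qquad \dot T_3=[T_1,T_2].
\end{equation}
To a solution we attach the time-dependent pencil
\begin{equation}\label{pencil}
T(\mu)=|z|^2\,T_1+\re(z^2)\,T_2+\im(z^2)\,T_3 .
\end{equation}
Thus $T^{11}=T_1+T_2$, $T^{22}=T_1-T_2$ and $T^{12}=T_3$. The next statement restricts the Lax formulation of \cite{BRR} to the unit circle.

\begin{proposition}[cf.\ \cite{BRR}]\label{Lax}
Every solution of \eqref{NS} exists for all time and is bounded. Its pencils at any two times are isospectral.
\end{proposition}
\begin{proof}
By homogeneity we may assume $z^2={\rm e}^{\ii\theta}$. Put $R=\sin\theta\,T_2-\cos\theta\,T_3$. Then
$$[T(\mu),R]=-[T_2,T_3]+\cos\theta\,[T_3,T_1]+\sin\theta\,[T_1,T_2]=\frac{\dd}{\dd t}T(\mu).$$
If $k(t)\in G$ solves $\dot kk^{-1}=-R$ with $k(0)=1$, it follows that $T(\mu)|_t=\Ad(k(t))\,T(\mu)|_0$. In particular $\|T(\mu)\|$ is constant. Averaging its square over $\theta$ shows that
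\begin{equation}\label{C}
C=2\|T_1\|^2+\|T_2\|^2+\|T_3\|^2
\end{equation}
is constant. Hence the solution is bounded and extends to all of $\R$.
\end{proof}

The following observation will be used in both of our applications.

\begin{lemma}\label{det}
On the space of symmetric $2\times2$ matrices, a linear form that vanishes on all $\mu\mu^{\rm T}$ is zero. A quadratic form that vanishes on all $\mu\mu^{\rm T}$ is a multiple of the determinant.
\end{lemma}
\begin{proof}
Write $P_{11}=p_0+p_1$, $P_{22}=p_0-p_1$, $P_{12}=p_2$, so that $\det P=p_0^2-p_1^2-p_2^2$. The matrices $\mu\mu^{\rm T}$ are the non-negative multiples of $(p_0,p_1,p_2)=(1,\cos\theta,\sin\theta)$. Both claims follow by comparing Fourier coefficients in $\theta$.
\end{proof}

\begin{corollary}\label{conserved}
For every symmetric matrix $P$, the quantity $\|T[P]\|^2-4\|T_1\|^2\det P$ is conserved by \eqref{NS}.
\end{corollary}
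\begin{proof}
By Proposition~\ref{Lax} and Lemma~\ref{det}, the change in $\|T[P]\|^2$ between two times equals $c\det P$, with $c$ independent of $P$. For $P={\bf 1}$ we have $T[P]=2T_1$, so $c$ is the change in $4\|T_1\|^2$.
\end{proof}

For $G={\rm SU}(2)$, take the basis
$$e_1=\frac12\begin{pmatrix}\ii&0\\0&-\ii\end{pmatrix},\quad e_2=\frac12\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad e_3=\frac12\begin{pmatrix}0&\ii\\ \ii&0\end{pmatrix},$$
and declare it orthonormal. It satisfies $[e_1,e_2]=e_3$ and its cyclic permutations. As in \cite{BRR}, the Jacobi elliptic functions of modulus $\kappa\in[0,1]$ give the solutions
\begin{equation}\label{Jacobi}
T_1=\kappa\,{\rm sn}_\kappa(t)\,e_1,\qquad T_2=\kappa\,{\rm cn}_\kappa(t)\,e_2,\qquad T_3=-{\rm dn}_\kappa(t)\,e_3 .
\end{equation}
For $\kappa=1$ the three coefficients are $\tanh t$, $\sech t$ and $-\sech t$.

\begin{remark}
A linear pencil $\mu_1X_1+\mu_2X_2$ in $\su(2)$ admits no non-trivial isospectral deformation. Its norms determine the Gram matrix of $X_1,X_2$, and hence the pair up to a rotation. The norms of \eqref{pencil} determine the Gram matrix of $T_1,T_2,T_3$ only up to multiples of ${\rm diag}(1,-1,-1)$, and the flow moves in exactly this direction. This is why the small group ${\rm SU}(2)$ will suffice.
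\end{remark}

\section{The Steklov spectrum}

\subsection{Weight spaces}
We first recall why the torus action method works.

\begin{proof}[Proof of Proposition~\ref{torus}]
Define the norm of $H^1(M,\C)$ by an auxiliary $(G\times\TT^2)$-invariant metric. Then $H^1(M,\C)$ is the Hilbert sum of the spaces $H_\mu$, and these are mutually orthogonal for every bounded $\TT^2$-invariant hermitian form. Composition with $k_\mu$ is a unitary operator on $H_\mu$. The direct sum $U$ of these operators is therefore unitary on $H^1(M,\C)$, and $E_g(Uu)=E_{g'}(u)$ for all $u$.

Let $m(u)$ be the integral of $|u|^2$ over $M$ in case a), and over $\partial M$ in case b). It is the same for both metrics, and $m(Uu)=m(u)$. The eigenvalues in question are the min-max values of $E_g/m$ and $E_{g'}/m$ on $H^1(M,\C)$, so they coincide.
\end{proof}

\subsection{Metrics from pencils}\label{metrics}
Let $(M^n,g)$, $n\geq3$, be compact and connected with non-empty boundary, and let $G\times\TT^2$ act on it by isometries. Fix a smooth map $b:M\to W$ which is $G$-equivariant, $\TT^2$-invariant, and zero near $\partial M$. A quadratic pencil $Q$ in $W$ then defines a $\TT^2$-invariant quadratic form on covectors,
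$$\gamma_Q(\xi)=|\xi|_g^2+\sum_{j,k}\langle Q^{jk},b\rangle\,\xi(Z_j)\,\xi(Z_k).$$
We call $Q$ \emph{admissible} if $\gamma_Q$ is positive definite. This holds for all sufficiently small $Q$.

Introduce the $2\times2$ matrices of functions
$$P_{jk}=g(Z_j,Z_k),\qquad S_{jk}=\langle Q^{jk},b\rangle.$$
The entries of $P$ are $G$-invariant. By the identity $\det({\bf 1}+XY)=\det({\bf 1}+YX)$, the determinant of $\gamma_Q$ in a $g$-orthonormal coframe is
\begin{equation}\label{delta}
\delta_Q=\det({\bf 1}+SP)=1+\langle Q[P],b\rangle+\det P\,\det S .
\end{equation}
For admissible $Q$, we pass from the conductivity $\gamma_Q$ to a metric in the standard way \cite{LeU}. Put $\alpha=1/(n-2)$, and let $g_Q$ be the Riemannian metric whose dual metric is $\delta_Q^{-\alpha}\gamma_Q$. Since $n\alpha-1=2\alpha$, we have
\begin{equation}\label{dv}
\dd v_{g_Q}=\delta_Q^{\alpha}\,\dd v_g,\qquad |\xi|^2_{g_Q}\,\dd v_{g_Q}=\gamma_Q(\xi)\,\dd v_g .
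\end{equation}
Moreover $g_Q=g$ wherever $b$ vanishes, and in particular near the boundary.

\begin{proposition}\label{iso}
If $Q$ and $Q'$ are admissible and isospectral, then $g_Q$ and $g_{Q'}$ have the same Steklov spectrum.
\end{proposition}
\begin{proof}
For $u\in H_\mu$, formula \eqref{dv} gives
$$E_{g_Q}(u)=\int_M\Bigl(|\dd u|_g^2+\langle Q(\mu),b\rangle\,|u|^2\Bigr)\dd v_g .$$
Choose $k_\mu\in G$ with $Q'(\mu)=k_\mu Q(\mu)$. By equivariance,
$$\langle Q'(\mu),b\circ k_\mu\rangle=\langle Q(\mu),b\rangle.$$
As $k_\mu$ is an isometry of $g$, a change of variables yields $E_{g_Q}(u\circ k_\mu)=E_{g_{Q'}}(u)$. Both metrics induce on $\partial M$ the same measure as $g$, so Proposition~\ref{torus}\,b) applies.
\end{proof}

\subsection{The volume along the flow}
Now let $\gf$ be simple and $W=\gf$. Take a solution of \eqref{NS}, and let $g_t$ be the metric defined by the pencil $\epsilon T$ at time $t$. By Proposition~\ref{Lax}, for small $\epsilon>0$ these metrics are defined for all $t\in\R$, and they converge smoothly to $g$ as $\epsilon\to0$, uniformly in $t$. By Proposition~\ref{iso} they all have the same Steklov spectrum.

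\begin{proposition}\label{volume}
As $\epsilon\to0$ we have, uniformly in $t$,
$$\frac{\dd}{\dd t}\vol(M,g_t)=\frac{n\,\epsilon^2}{(n-2)^2\dim\gf}\left(\int_M\|b\|^2\det P\,\dd v_g\right)\frac{\dd}{\dd t}\|T_1\|^2+O(\epsilon^3).$$
\end{proposition}
\begin{proof}
The volume $\int_M\delta_Q^\alpha\,\dd v_g$ is a smooth function of the coefficients of $Q$ near $Q=0$. We compute its Taylor polynomial of order two. For $Q=\epsilon T$, formula \eqref{delta} gives
\begin{align*}
\delta_Q^\alpha={}&1+\epsilon\alpha\langle T[P],b\rangle+\epsilon^2\,\frac{\alpha(\alpha-1)}{2}\langle T[P],b\rangle^2\\
&+\epsilon^2\alpha\det P\,\bigl(\langle T_1,b\rangle^2-\langle T_2,b\rangle^2-\langle T_3,b\rangle^2\bigr)+O(\epsilon^3).
\end{align*}
Since $P$ and $\dd v_g$ are $G$-invariant, we may replace $b$ by $\Ad(k)b$ under the integral and average over $k\in G$. The adjoint representation is irreducible and non-trivial. Hence, for $X\in\gf$, the average of $\langle X,\Ad(k)b\rangle$ is zero and that of $\langle X,\Ad(k)b\rangle^2$ is $\|X\|^2\|b\|^2/\dim\gf$. The linear term therefore drops out, and the coefficient of $\epsilon^2$ in the volume is
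$$\int_M\frac{\|b\|^2}{\dim\gf}\left(\frac{\alpha(\alpha-1)}2\|T[P]\|^2+\alpha\det P\,\bigl(3\|T_1\|^2-C\bigr)\right)\dd v_g,$$
with $C$ as in \eqref{C}. By Corollary~\ref{conserved}, the expression in large brackets differs by a function independent of $t$ from
$$\bigl(2\alpha(\alpha-1)+3\alpha\bigr)\|T_1\|^2\det P=\frac{n}{(n-2)^2}\,\|T_1\|^2\det P .$$
Finally, the differential of the Taylor remainder at $Q=\epsilon T$ is $O(\epsilon^2)$, and $\dot Q=O(\epsilon)$. Both estimates are uniform in $t$ because the solution is bounded. So the remainder contributes $O(\epsilon^3)$ to the derivative.
\end{proof}

We can now prove our first main result.

\begin{theorem}\label{balls}
Let $(M,g)$ be the Euclidean unit ball $B^n$ with $n\geq6$, or the flat manifold $B^3\times\TT^2$. Every $C^\infty$-neighbourhood of $g$ contains a smooth periodic family of metrics $g_t$, $t\in\R$, with the following properties:
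\begin{itemize}
\item[(i)] $g_t=g$ on a fixed neighbourhood of $\partial M$;
\item[(ii)] the Steklov spectrum of $g_t$ does not depend on $t$;
\item[(iii)] $\vol(M,g_t)$ is strictly increasing on some interval.
\end{itemize}
\end{theorem}
\begin{proof}
Let $G={\rm SU}(2)$, and let $\chi\not\equiv0$ be a smooth function with compact support in $(0,1)$.

For the ball, write points as $p=(x,y,w)\in\C^2\oplus\C\oplus\R^{n-6}$. The two circles of $\TT^2$ act by scalar multiplication on $x$ and on $y$, and $G$ acts on the column vector $x$. Put
$$b(p)=\ii\,\chi(|p|)\bigl(xx^*-\tfrac12|x|^2\,{\bf 1}\bigr)\in\su(2).$$
Here $\det P=|x|^2|y|^2$. For $B^3\times\TT^2$, regard $B^3$ as the unit ball in $\su(2)$ with the adjoint action, let $\TT^2$ act by translations, and put $b(p,y)=\chi(|p|)\,p$. Here $\det P=1$.

In both cases $b$ is as required in \S\ref{metrics}, and $\int_M\|b\|^2\det P\,\dd v_g>0$. Take the periodic solution \eqref{Jacobi} with $0<\kappa<1$. The resulting metrics satisfy (i) and (ii). If ${\rm K}$ denotes the quarter period, then $\|T_1\|^2=\kappa^2{\rm sn}^2_\kappa(t)$ has positive derivative on $[{\rm K}/3,2{\rm K}/3]$. Proposition~\ref{volume} gives (iii) on this interval for all small $\epsilon$.
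\end{proof}

\begin{remark}
On the interval in (iii) the metrics are pairwise non-isometric. By Weyl's law they are also neither Dirichlet nor Neumann isospectral, in contrast to the examples of \cite{GHW}.
\end{remark}

\subsection{Dimension four}
For $\kappa=1$, the pencil of \eqref{Jacobi} takes values in a plane at $t=0$, and in a line as $t\to\infty$. To compare these two pencils a circle group is enough, and this saves one dimension.

\begin{theorem}\label{pairs}
For every $n\geq4$ and every $\Lambda>0$ there are two metrics on $B^2\times\TT^{n-2}$ which agree near the boundary, have the same Steklov spectrum, and whose volumes have ratio greater than $\Lambda$.
\end{theorem}
\begin{proof}
Let $g$ be the standard flat metric, and let $\TT^2$ translate the first two circle factors, so that $P={\bf 1}$. The group $G={\rm U}(1)$ rotates the disc $B^2$, and acts by multiplication on $W=\C$, with inner product $\re(w\bar w')$. In polar coordinates on the disc, put $b=\chi(r){\rm e}^{\ii\varphi}$, where $\chi$ is smooth with compact support in $(0,1)$ and $0\leq\chi<1$.

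The pencils $Q(\mu)=z^2$ and $Q'(\mu)=|z|^2$ have the same modulus, so they are isospectral. The corresponding matrices are
$$S=\chi\begin{pmatrix}\cos\varphi&\sin\varphi\\ \sin\varphi&-\cos\varphi\end{pmatrix},\qquad S'=\chi\cos\varphi\begin{pmatrix}1&0\\0&1\end{pmatrix}.$$
Since $\chi<1$, both pencils are admissible. By Proposition~\ref{iso}, $g_Q$ and $g_{Q'}$ are Steklov isospectral. By \eqref{delta} and \eqref{dv},
$$\vol(M,g_Q)=\int_M(1-\chi^2)^{\alpha}\,\dd v_g,\qquad \vol(M,g_{Q'})=\int_M(1+\chi\cos\varphi)^{2\alpha}\,\dd v_g .$$
The second integrand is at least $1$ on half of $M$, so the second volume is at least $\frac12\vol(M,g)$. The first volume tends to zero as $\chi\to1$ pointwise on $(0,1)$.
\end{proof}

\section{Factorisation and the Laplace spectrum}

Proposition~\ref{volume} shows that the construction of \S\ref{metrics} cannot simply be repeated for the Laplacian, whose spectrum determines the volume. We get around this by replacing the quadratic pencil with a linear factor. Positive pencils can be factorised by a theorem of Rosenblatt \cite{Ros}, and it is shown in \cite{BRR} that the Nahm--Schmid flow lifts to the factors. We need only a limiting case of rank one, where the factor can be written down.

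\subsection{Factorising the solution with $\kappa=1$}
For $t\geq0$, define $s\in(0,\pi/4]$ by $\cos2s=\tanh t$ and $\sin2s=\sech t$. The value $s=0$ corresponds to $t=\infty$. The pencil of \eqref{Jacobi} with $\kappa=1$ satisfies
$$\tfrac12\bigl(|z|^2\,{\bf 1}-2\ii\,T(\mu)\bigr)=\begin{pmatrix}|z|^2\cos^2s&-\ii\bar z^2\cos s\sin s\\ \ii z^2\cos s\sin s&|z|^2\sin^2s\end{pmatrix}=L_s(\mu)L_s(\mu)^*,$$
where
\begin{equation}\label{L}
L_s(\mu)=\begin{pmatrix}\bar z\cos s\\ \ii z\sin s\end{pmatrix}\in\C^2 .
\end{equation}
The map $L_s$ is $\R$-linear in $\mu$, and $|L_s(\mu)|=|z|$ for all $s$. Hence the ${\rm U}(2)$-orbit of $L_s(\mu)$ does not depend on $s$.

\subsection{The metrics}
Let $S^3\subset\C^2$ be the unit sphere, and let $\vartheta$ be the 1-form dual to the unit vector field $x\mapsto\ii x$. It is ${\rm U}(2)$-invariant. Define functions and 2-forms on $S^3$ by
$$\phi^s_\mu(x)=\re\bigl(L_s(\mu)^*x\bigr),\qquad \Omega^s_\mu=\dd(\phi^s_\mu\vartheta).$$
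Both are linear in $\mu$. We write $\phi^s_j$ and $\Omega^s_j$ for their values at the standard basis vectors of $\R^2$.

Let $(N,h)$ be a closed connected Riemannian manifold with an effective isometric action of $\TT^2$, and put $P_{jk}=h(Z_j,Z_k)$. Then $\det P>0$ on an open dense subset of $N$. Fix any $\epsilon>0$, and define a metric $g^s$ on $S^3\times N$ by
\begin{equation}\label{gs}
|X+Y|^2_{g^s}=|X|^2+\Bigl|Y-\epsilon\,\vartheta(X)\sum_j\phi^s_jZ_j\Bigr|_h^2,\qquad X\in{\rm T}S^3,\ Y\in{\rm T}N .
\end{equation}
This metric is $\TT^2$-invariant, and its volume form is that of the product metric. It is a connection metric of the type used in \cite{Sch01b}; the new ingredient is the family \eqref{L}. The projection to $S^3$ is a Riemannian submersion with totally geodesic fibres, and the horizontal lift of $X$ is
$$\tilde X=X+\epsilon\,\vartheta(X)\sum_j\phi^s_jZ_j.$$

\begin{proposition}\label{Laplace}
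The Laplace spectrum of $g^s$ does not depend on $s$.
\end{proposition}
\begin{proof}
For $u\in H_\mu$ we have $\tilde Xu=Xu+\ii\epsilon\,\phi^s_\mu\vartheta(X)u$. Therefore
$$E_{g^s}(u)=\int_{S^3\times N}\Bigl(\bigl|\dd_{S^3}u+\ii\epsilon\,\phi^s_\mu\,u\,\vartheta\bigr|^2+|\dd_Nu|^2\Bigr),$$
where norms and measure are those of the product metric. Choose $k_\mu\in{\rm U}(2)$ with $k_\mu L_0(\mu)=L_s(\mu)$, and let it act on the factor $S^3$. Then $k_\mu^*(\phi^s_\mu\vartheta)=\phi^0_\mu\vartheta$, whence $E_{g^0}(u\circ k_\mu)=E_{g^s}(u)$. Now apply Proposition~\ref{torus}\,a).
\end{proof}

\subsection{The scalar curvature}
It remains to show that the deformation is non-trivial. We normalise the norm of 2-forms so that the wedge product of two orthonormal covectors has length one. For a symmetric matrix $P$, put
$$F_s[P]=\sum_{j,k}P_{jk}\,\langle\Omega^s_j,\Omega^s_k\rangle\in C^\infty(S^3).$$
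The vertical part of $[\tilde X,\tilde X']$ is $\epsilon\sum_j\Omega^s_j(X,X')Z_j$. O'Neill's formula \cite[9.37]{Besse} thus gives
\begin{equation}\label{scal}
\scal(g^s)=6+\scal(h)-\tfrac12\epsilon^2F_s[P].
\end{equation}

\begin{lemma}\label{F}
The function $F_s[{\bf 1}]$ has maximum $3+\sqrt{1+3\sin^22s}$. For each symmetric matrix $P$, the quantities
$$\int_{S^3}F_s[P]\qquad\text{and}\qquad\int_{S^3}F_s[P]^2-2\pi^2\sin^22s\,\det P$$
are independent of $s$.
\end{lemma}
\begin{proof}
Let $\phi=\re(L^*x)$ with $L\in\C^2$. The two terms of $\dd(\phi\vartheta)=\dd\phi\wedge\vartheta+\phi\,\dd\vartheta$ are orthogonal, and $|\dd\vartheta|=2$. The norm of $\dd\phi\wedge\vartheta$ is that of the component of $L$ orthogonal to the complex line $\C x$. Hence
$$|\dd(\phi\vartheta)|^2=|L|^2-|L^*x|^2+4\phi^2 .$$
Use the coordinates $y_1=x_1$, $y_2=\ii\bar x_2$ on $\C^2$. From \eqref{L},
$$L_s(\mu)^*x=zy_1\cos s+\overline{zy_2}\,\sin s,\qquad \phi^s_\mu=\re\bigl(z(y_1\cos s+y_2\sin s)\bigr).$$
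Summing over $z=1$ and $z=\ii$, we obtain
\begin{align*}
F_s[{\bf 1}]&=2-2\bigl(|y_1|^2\cos^2s+|y_2|^2\sin^2s\bigr)+4\,|y_1\cos s+y_2\sin s|^2\\
&=3+\eta_1\cos2s+2\eta_2\sin2s,
\end{align*}
where $\eta_1=|y_1|^2-|y_2|^2$ and $\eta_2=2\re(y_1\bar y_2)$. These are two components of a Hopf map, which pushes the measure of $S^3$ forward to a uniform measure on the unit sphere $S^2$. This gives the stated maximum, and also
\begin{equation}\label{square}
\int_{S^3}F_s[{\bf 1}]^2=2\pi^2\left(9+\frac{\cos^22s+4\sin^22s}{3}\right)=2\pi^2\left(\frac{28}{3}+\sin^22s\right).
\end{equation}

Next, $F_s[\mu\mu^{\rm T}]=|\Omega^s_\mu|^2$ differs from $F_0[\mu\mu^{\rm T}]$ only by the action of an element of ${\rm U}(2)$. The integrals of these two functions therefore agree, and so do the integrals of their squares. By Lemma~\ref{det}, for all $P$,
$$\int_{S^3}\bigl(F_s[P]-F_0[P]\bigr)=0,\qquad \int_{S^3}\bigl(F_s[P]^2-F_0[P]^2\bigr)=c(s)\det P .$$
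Taking $P={\bf 1}$ and using \eqref{square}, we find $c(s)=2\pi^2\sin^22s$.
\end{proof}

\begin{theorem}\label{main}
Let $N$ be any closed connected Riemannian manifold with an effective isometric action of $\TT^2$. The metrics $g^s$, $0\leq s\leq\pi/4$, on $S^3\times N$ are Laplace isospectral and pairwise non-isometric.
\end{theorem}
\begin{proof}
Isospectrality is Proposition~\ref{Laplace}. Square \eqref{scal} and integrate, first over $S^3$ and then over $N$. By Lemma~\ref{F},
$$\int\scal(g^s)^2\,\dd v_{g^s}=\int\scal(g^0)^2\,\dd v_{g^0}+\frac{\pi^2\epsilon^4}{2}\,\sin^22s\int_N\det P\,\dd v_h .$$
This Riemannian invariant is strictly increasing on $[0,\pi/4]$.
\end{proof}

\begin{corollary}\label{low}
The five-manifold $S^3\times\TT^2$, and the simply connected manifolds $S^3\times S^m$ with $m\geq3$, carry continuous families of Laplace isospectral real-analytic metrics in which no two members have isometric non-empty open subsets. The families can be chosen arbitrarily close to the standard product metric.
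\end{corollary}
\begin{proof}
Take for $N$ the standard flat torus, or the unit sphere in $\C^2\oplus\R^{m-3}$ with the diagonal action of $\TT^2$ on $\C^2$. The metrics \eqref{gs} are real-analytic, and they tend to the product metric as $\epsilon\to0$.

An isometry between connected open subsets of complete, simply connected, real-analytic Riemannian manifolds extends to a global isometry \cite[Ch.~VI, \S6]{KN}. So it suffices to distinguish the universal covers. For $S^3\times S^m$ this is Theorem~\ref{main}. For $S^3\times\TT^2$ we have $P={\bf 1}$, and \eqref{scal} and Lemma~\ref{F} give
$$\min\scal(g^s)=6-\tfrac12\epsilon^2\Bigl(3+\sqrt{1+3\sin^22s}\Bigr),$$
which is strictly decreasing on $[0,\pi/4]$.
\end{proof}

\end{document}
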